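\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\HH}{\mathscr H}
\newcommand{\ba}{\mathbf a}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}

\begin{document}

\title[Order by disorder, with order]{Order by disorder, with order:\\ infrared bounds without Gaussian domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an infrared bound for classical spin systems with arbitrary bounded, symmetric interactions on the bonds of the hypercubic or body-centered lattice in dimensions $d\ge3$. It holds at every temperature, in a suitable Gibbs state, and reduces long-range order to a finite-volume criterion. We use it to show that ``order by disorder'' can break a continuous symmetry. The body-centered $O(n)$ antiferromagnet with competing couplings has collinear N\'eel states at low temperature for all $d\ge3$ and $n\ge2$; sublattice N\'eel order in these dimensions was anticipated by Biskup, Chayes and Kivelson. The antiferromagnetic $RP^2$ model, whose ground states have extensively many free parameters, has staggered nematic order.
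\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
For classical lattice spins in three or more dimensions, the breaking of a continuous symmetry is usually established through the infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FSS}; see also~\cite{FILS,Biskup}. The bound says that, away from $k=0$, the Fourier transform of the two-point function is at most of order $T/|k|^2$. This is integrable, so at low temperature $T$ most of the weight sits at the origin.

The proof, by Gaussian domination, asks a lot of the Hamiltonian. Up to one-sided terms, the interaction across a plane lying \emph{between} sites must be a sum of squared differences of observables and their mirror images. Frustration tends to spoil this property. The substitutes have restrictions of their own. Balaban's renormalization group~\cite{Balaban} expands around an isolated orbit of nondegenerate ground states, and the argument of Garban and Spencer~\cite{GS} is tied to the Nishimori line.

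Planes \emph{through} sites are more accommodating. They yield reflection positivity for any symmetric interaction that does not jump across them. Their customary use, however, is to supply chessboard estimates for a Peierls argument, which detects only discrete order. Biskup, Chayes and Kivelson~\cite{BCK} took this route for the XY antiferromagnet on $\Z^2$ with nearest and next-nearest neighbor couplings. Its ground states consist of two N\'eel sublattices at an arbitrary relative angle, and they proved that at low temperature the angle is locked near $0$ or $\pi$. N\'eel order itself is forbidden in two dimensions~\cite{MW}. They anticipated that the sublattices do order when $d\ge3$, for spins with any number $n\ge2$ of components, but regarded a proof as a distant prospect.

\subsection{Foreground}
We will show that reflections through sites already imply an infrared bound, provided enough of the mirrors are oblique to one another. No assumption is needed on the sign, smoothness or minima of the interaction. Two models will illustrate what this gives.

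The first lives on the body-centered lattice $\Z^d\cup(\Z^d+h)$, where $h=(\frac12,\dots,\frac12)$. Call $\{x,y\}$ an \emph{axial} bond if $y-x=\pm e_i$ and a \emph{diagonal} bond if $y-x\in\{\pm\frac12\}^d$. For unit spins $S_x\in\R^n$, let
\begin{equation}\label{H1}
\HH=\sum_{\text{axial}}(1+S_x\cdot S_y)+\gamma\sum_{\text{diagonal}}S_x\cdot S_y,
\qquad 0<|\gamma|<\gamma_d:=d\,2^{2-d}.
\end{equation}
For $d=2$ this is the model of~\cite{Henley,BCK}, turned by $45^\circ$. For $d=3$ it is the $J_1$--$J_2$ antiferromagnet on the bcc lattice, which goes back to Shender~\cite{Shender}. No Hamiltonian for $d\ge3$ is written down in~\cite{BCK}, and \eqref{H1} is the extension that keeps the two N\'eel sublattices. With $\eta_x=(-1)^{\lfloor x_1\rfloor+\dots+\lfloor x_d\rfloor}$, its ground states are
\begin{equation}\label{GS}
S^\star_x=\eta_x\ba\quad(x\in\Z^d),\qquad S^\star_x=\eta_x\ba'\quad(x\in\Z^d+h),
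\end{equation}
where $\ba$ and $\ba'$ are unrelated unit vectors. Gaussian domination is not available here. A plane bisecting axial bonds of one sublattice contains sites of the other, and the spin flip that would make those bonds ferromagnetic reverses the sign of $\gamma$ on one side.

The second model is much more degenerate. For unit spins $S_x\in\R^3$ on $\Z^d$, let
\begin{equation}\label{H2}
\HH=\sum_{\text{axial}}(S_x\cdot S_y)^2.
\end{equation}
This is the antiferromagnetic $RP^2$ model, whose ordered phase in $d=3$ is known from simulations~\cite{BFMM}. Its ground states are the configurations in which neighbors are orthogonal. They include every proper three-coloring by an orthonormal frame, families with one free angle per two sites, and stacks of diagonal planes along which the spin performs a random walk. So the energy alone does not single out any order.

\subsection{Order by disorder}
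In both models the order is chosen by fluctuations, in the sense of~\cite{Villain,Shender,Henley}: the favored ground states are those with the most low-energy configurations nearby. A proof along these lines has two parts. One must identify the selected states, which is a free-energy calculation and gives only local information. One must then show that the selected pattern persists over arbitrarily long distances at a fixed temperature. In~\cite{BCK,BCN,BCS} the second part is a contour argument, and the broken symmetry is discrete. Here it will be an infrared bound whose constant does not depend on the temperature or on the interaction.

Several ingredients come from earlier work. The spectral representation of reflection positive two-point functions is classical; see~\cite{Sokal}. Diagonal reflections were used for Ising ferromagnets by Messager and Miracle-Sol\'e~\cite{MM}. The closest antecedent of Section~\ref{sec:IR} is the sliding-scale infrared bound of Aizenman and Duminil-Copin~\cite{AD}. It combines spectral representations in axial and diagonal directions to compare different momenta in Ising and $\varphi^4$ models.

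In those models, correlation inequalities provide a canonical state that is reflection positive in all directions at once. For a general interaction there is no such canonical state, and producing a substitute is our main task. We do it with a weak long-range perturbation. Reflection positive long-range interactions are treated in~\cite{FILS}, and their strict positivity was used by Frank and Lieb~\cite{FL} to obtain symmetry of optimizers. The spin-wave calculation for \eqref{H1} follows~\cite{Henley,BCK}, including the use of an auxiliary mass.

\section{Main results}

\subsection{Long-range order}
Throughout, $d\ge3$ and $\LL$ is either $\Z^d$ or $\Z^d\cup(\Z^d+h)$. The spins take values in a standard Borel space with an \emph{a priori} probability measure, which is uniform in the two examples. The formal Hamiltonian is
\begin{equation}\label{H}
\HH=\sum_{\text{axial}}U_1(S_x,S_y)+\sum_{\text{diagonal}}U_2(S_x,S_y),
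\end{equation}
where $U_1$ and $U_2$ are bounded, measurable and symmetric in their arguments. The second sum is absent when $\LL=\Z^d$. Gibbs states at inverse temperature $\beta$ are defined by the DLR equations~\cite{Georgii}.

The vectors $\pm e_i\pm e_j$ with $i\ne j$ will be called \emph{roots}. They generate the even sublattice $Q$ of $\Z^d$. Let $Q^*$ be the dual lattice and let $\widehat Q=\R^d/2\pi Q^*$, with normalized Haar measure $\dd k$. The function
\[
E(k)=\max_{\alpha\text{ a root}}\bigl(1-\cos k\cdot\alpha\bigr)
\]
on $\widehat Q$ vanishes only at $k=0$, where it is of order $|k|^2$. Hence $1/E$ is integrable.

\begin{theorem}\label{thm:IR}
Consider any Hamiltonian \eqref{H} and any $\beta\ge0$. Let $\phi$ be a bounded measurable function of one spin with values in a Euclidean space, and write $\phi_x=\phi(S_x)$. Then there is a translation-invariant Gibbs state in which $\delta=\langle|\phi_0-\phi_\alpha|^2\rangle$ is the same for all roots $\alpha$ and
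\begin{equation}\label{IR}
\langle\phi_0\cdot\phi_x\rangle=m^2+\int_{\widehat Q}e^{\ii k\cdot x}\,\widehat G(k)\,\dd k
\quad(x\in Q),\qquad
0\le\widehat G(k)\le\frac{8^{d-1}\delta}{E(k)},
\end{equation}
for some $m\ge0$ and some function $\widehat G$.
\end{theorem}

To interpret this, let $\bar\phi_\ell$ be the average of $\phi_x$ over $Q_\ell=Q\cap[-\ell,\ell]^d$. By the ergodic theorem, $\bar\phi_\ell$ converges in $L^2$ to a limit $M$, which is the mean of $\phi_0$ in the $Q$-ergodic component. We have $\langle|M|^2\rangle=m^2$, and \eqref{IR} gives, for every $\ell\ge0$,
\begin{equation}\label{block}
\bigl\langle|\bar\phi_\ell-M|^2\bigr\rangle\le\kappa_\ell\,\delta,
\qquad
\kappa_\ell=8^{d-1}\int_{\widehat Q}\Bigl|\frac1{|Q_\ell|}\sum_{x\in Q_\ell}e^{\ii k\cdot x}\Bigr|^2\frac{\dd k}{E(k)}.
\end{equation}
The numbers $\kappa_\ell$ depend only on $\ell$ and $d$, and they tend to zero by dominated convergence. So order in a box of fixed size forces order at infinity. The simplest instance is the following.

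\begin{corollary}\label{cor}
There is $c_d>0$ with the following property. Suppose that the spins are unit vectors, and that $\langle S_x\cdot S_y\rangle\ge1-c_d$ on axial bonds in every translation-invariant Gibbs state. Then some Gibbs state has $|\langle S_0\rangle|^2\ge\frac12$. In particular, this holds for large $\beta$ if $\HH=\sum_{\text{\rm axial}}u(S_x\cdot S_y)$ on $\Z^d$, the \emph{a priori} measure is uniform, and $u$ is any continuous function on $[-1,1]$ whose only minimizer is $1$.
\end{corollary}

For the two frustrated models we obtain:

\begin{theorem}\label{thm:Neel}
Consider the model \eqref{H1} with $d\ge3$, $n\ge2$ and $0<|\gamma|<\gamma_d$. There are constants $\beta_0,C<\infty$ and a function $\epsilon(\beta)$, tending to zero as $\beta\to\infty$, such that the following holds for $\beta\ge\beta_0$. For each unit vector $\ba$ and each choice of sign, there are a Gibbs state and a unit vector $\ba'$ with $|\ba'\mp\ba|\le\epsilon(\beta)$ such that $\langle S_0\rangle$ is a positive multiple of $\ba$ and
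\begin{equation}\label{near}
\bigl\langle|S_x-S^\star_x|^2\bigr\rangle\le C/\beta\qquad\text{for all }x,
\end{equation}
where $S^\star$ is the ground state \eqref{GS}.
\end{theorem}

Thus both sublattices have N\'eel order, and the two N\'eel vectors are nearly parallel or nearly antiparallel. The $O(n)$ symmetry is broken together with the discrete symmetry studied in~\cite{BCK}.

\begin{theorem}\label{thm:RP2}
Consider the model \eqref{H2} with $d\ge3$. For each $\epsilon>0$, all sufficiently large $\beta$ and each unit vector $\ba$, there is a Gibbs state with
\[
\bigl\langle(S_x\cdot\ba)^2\bigr\rangle\ge1-\epsilon\quad(x\text{ even}),
\qquad
\bigl\langle(S_x\cdot\ba)^2\bigr\rangle\le\epsilon\quad(x\text{ odd}).
\]
\end{theorem}

These theorems produce Gibbs states and do not classify them. The method requires that no bond cross a diagonal mirror, so it does not cover next-nearest neighbor couplings on $\Z^3$. Nor does it address the questions about decay of correlations in $d=2$ raised in~\cite{BCK}. For the unfrustrated planar model with $n\ge3$, exponential decay was recently proved in~\cite{OpenAI,DHY}.

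\subsection{Outline of the proof}
For each root $\alpha$, the planes $\alpha\cdot x\in\Z$ are mirrors of $\LL$ that no bond crosses. Theorem~\ref{thm:IR} rests on three observations.
\begin{enumerate}
\item Reflection positivity in direction $\alpha$ makes $\widehat G$ a mixture of Poisson kernels on each line parallel to $\alpha$. Consequently $\sin^2(k\cdot\alpha/2)\widehat G(k)$ is bounded by a multiple of its average over that line.
\item If $\alpha'$ is oblique to $\alpha$, that average is controlled by the analogous quantity for $\alpha'$. After $d$ such steps we have averaged over the whole torus, and the result is a multiple of $\delta$.
\item There is a single Gibbs state whose two-point function is reflection positive in all root directions.
\end{enumerate}

The last point needs an argument. A periodic box that is cut in two by the mirrors of one root is not cut in two by the mirrors oblique to them, and different boxes might lead to different states. We add a small ferromagnetic interaction that remains reflection positive when a test term is subtracted from it. In a box adapted to one root, the subtraction can only lower the pressure. The pressure does not depend on the box, so this constrains \emph{every} translation-invariant Gibbs state of the perturbed system, for every root. We then remove the perturbation.

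Section~\ref{sec:SW} contains the local analysis of the two models. Section~\ref{sec:LRO} proves Theorem~\ref{thm:IR}, independently of Section~\ref{sec:SW}, and then combines the two.

We use the following standard facts about periodic, absolutely summable interactions \cite[Chapters 4, 5 and 14--16]{Georgii}. The word ``exponent'' refers to the logarithm of the Boltzmann weight, such as $-\beta\HH$.
\begin{enumerate}
\item[(F1)] The pressure exists and does not depend on boundary conditions. It changes by at most the supremum norm, per unit volume, of a term added to the exponent.
\item[(F2)] The pressure is the maximum, over periodic states, of the entropy density plus the mean density of the exponent. The maximizers are the periodic Gibbs states. Hence adding a periodic term to the exponent changes the pressure by at least the mean density of that term in any periodic Gibbs state.
\item[(F3)] A translation-invariant interaction has translation-invariant Gibbs states. The $Q$-ergodic components of such a state are Gibbs states. If interactions converge in norm, then their Gibbs states converge along a subsequence, on bounded local functions, to a Gibbs state of the limit.
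\end{enumerate}
Constants $C$ and $c$ are positive, independent of $\beta$, and may change from line to line.

\section{Spin-wave calculations}\label{sec:SW}

\subsection{Harmonic approximation}
Here and in the next subsection we treat the model \eqref{H1}. All densities, including the pressure $p(\beta)$, are taken per unit cell of $\Z^d$, which contains two spins. We put $q=n-1$.

For a periodic random field $\xi_x\in\R^n$ with finite second moments, let $e(\xi)$ be the mean density of the quadratic form
\begin{equation}\label{form}
\frac12\sum_{\text{axial}}|\xi_x+\xi_y|^2+\gamma\sum_{\text{diagonal}}\xi_x\cdot\xi_y.
\end{equation}
On unit spins this form equals $\HH$. In Fourier variables on the two sublattices it has the matrix
\[
\begin{pmatrix}D_1&D_2\\D_2&D_1\end{pmatrix},\qquad
D_1=2\sum_{i=1}^d\cos^2\frac{k_i}2,\qquad
D_2=\gamma\,2^{d-1}\prod_{i=1}^d\cos\frac{k_i}2 .
\]
The inequality of arithmetic and geometric means gives $|D_2|\le(|\gamma|/\gamma_d)D_1$. So \eqref{form} is at least $1-|\gamma|/\gamma_d$ times its first sum, both in mean density and on a torus. Each $S^\star$ lies in the kernel of the form, and thus $e(S)=e(S-S^\star)$.

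For $\lambda\ge0$ and $z\in[-1,1]$, define
\begin{multline*}
F_\lambda(z)=\frac12\int_{[-\pi,\pi]^d}\Bigl\{(n-2)\log\bigl((D_1+\lambda)^2-D_2^2\bigr)\\
+\log\bigl((D_1+\lambda)^2-z^2D_2^2\bigr)\Bigr\}\frac{\dd^dk}{(2\pi)^d}.
\end{multline*}
The spin-wave free energy is $F=F_0$. It is finite, and $F_\lambda\downarrow F$ as $\lambda\downarrow0$. Since $D_2\ne0$ almost everywhere,
\begin{equation}\label{min}
F(z)>F(1)\qquad\text{whenever }|z|<1.
\end{equation}
Let $\Sigma$ be the area of the unit sphere in $\R^n$, and set
\[
P(\beta)=p(\beta)+q\log(\beta/\pi)+2\log\Sigma .
\]

\begin{theorem}\label{thm:SW}
We have $\liminf_{\beta\to\infty}P(\beta)\ge-F(1)$. Conversely, suppose that for a sequence $\beta_j\to\infty$ there are $Q$-invariant Gibbs states satisfying \eqref{near}, with a fixed $C$ and with vectors $(\ba_j,\ba_j')\to(\ba,\ba')$. Then $\limsup_jP(\beta_j)\le-F(\ba\cdot\ba')$.
\end{theorem}

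Before proving this we record a consequence of its first part.

\begin{lemma}\label{lem:energy}
For large $\beta$, every $Q$-invariant Gibbs state of \eqref{H1} satisfies $\langle|S_x+S_y|^2\rangle\le C/\beta$ on all axial bonds.
\end{lemma}

\begin{proof}
On a torus, bound $\HH$ from below by a multiple of its axial part, and keep only a spanning tree of each sublattice. Integrating out leaves one at a time gives $p(\beta)\le-q\log\beta+C$. With the lower bound in Theorem~\ref{thm:SW} and (F2), this yields
\[
\tfrac12\beta\,e(S)\le p(\beta/2)-p(\beta)\le C.
\]
Now $e(S)$ dominates a multiple of the axial part, and there are finitely many bonds modulo~$Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:SW}}
For a unit vector $\ba$, let $\Phi_{\ba}$ be the radial, volume-preserving map from a ball in $\ba^\perp$ onto the sphere minus $-\ba$. It satisfies
\[
\Phi_{\ba}(u)=\ba+u+O(|u|^2),\qquad |u|\le C|\Phi_{\ba}(u)-\ba|.
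\]
Write $S_x=\Phi_{S_x^\star}(u_x/\sqrt\beta)$, so that $u_x\in\ba^\perp$ on one sublattice and $u_x\in\ba'^\perp$ on the other. Let $s(u)$ be the entropy density of $u$ relative to Lebesgue measure. By (F2), every periodic state satisfies
\begin{equation}\label{var}
P(\beta)\ge s(u)-e\bigl(\sqrt\beta\,(S-S^\star)\bigr)-q\log\pi,
\end{equation}
with equality for Gibbs states.

The orthogonal projection from $\ba^\perp$ to $\ba'^\perp$ has singular values $1$, repeated $n-2$ times, and $|\ba\cdot\ba'|$. Add $\lambda\sum|u_x|^2$ to \eqref{form}, with $\lambda>0$, and compute the Gaussian integral on a large torus. The Gibbs variational inequality then gives
\begin{equation}\label{gauss}
s(u)-e(u)-\lambda\|u\|^2-q\log\pi\le-F_\lambda(\ba\cdot\ba')
\end{equation}
for every periodic $u$ with finite second moments. Here $\|u\|^2$ is the mean density of $\sum|u_x|^2$, and the second moments make boundary terms negligible. Equality holds for the stationary Gaussian field of this massive form.

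\emph{Lower bound.} Take $\ba'=\ba$. Restrict that Gaussian field to a cube of even side $\ell$, condition it on $\max|u_x|\le K$, and tile the lattice with independent copies. For large $\beta$ this defines a periodic state to which \eqref{var} applies. As $\beta\to\infty$, the field $\sqrt\beta(S-S^\star)$ converges uniformly to $u$. Next let $K\to\infty$, which removes the conditioning in both the entropy and the energy. The resulting field has at least the entropy density of the stationary one, and its energy density differs by $O(1/\ell)$ at fixed $\lambda$. Letting $\ell\to\infty$ gives $\liminf P\ge-F_\lambda(1)$. Finally let $\lambda\downarrow0$.

\emph{Upper bound.} By \eqref{near}, the fields $u^{(j)}$ have bounded second moments. Identify their target spaces by rotations that tend to the identity. Pass to a subsequence along which the upper limit is attained and $u^{(j)}$ converges in law to a field $u$. Then $\xi^{(j)}=\sqrt{\beta_j}(S-S^\star)$ also converges in law to $u$, with bounded second moments.

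In a finite cube, differential entropy is upper semicontinuous along this sequence. Indeed, relative entropy with respect to the density proportional to $\exp(-\sum|u_x|)$ is lower semicontinuous, and first moments converge. The entropy density is an infimum over cubes of even side, so $\limsup s(u^{(j)})\le s(u)$.

For the energy, approximate the square root of the nonnegative symbol of \eqref{form} uniformly by a matrix of trigonometric polynomials. Then, up to an arbitrarily small multiple of $\|\xi\|^2$, the quantity $e(\xi)$ is the mean of a nonnegative continuous local function. Fatou's lemma gives $\liminf e(\xi^{(j)})\ge e(u)$.

By equality in \eqref{var}, and then \eqref{gauss}, we get
\[
\limsup_j P(\beta_j)\le-F_\lambda(\ba\cdot\ba')+\lambda\|u\|^2.
\]
Let $\lambda\downarrow0$. \qed

\subsection{Soft modes}
We turn to the model \eqref{H2}. Its zero modes rule out a Gaussian approximation, so we count powers of $\sigma=\beta^{-1/2}$ instead. Confine the even spins to within $\sigma$ of a pole and the odd spins to within $\sigma$ of the equator. This shows that the pressure per site obeys
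\begin{equation}\label{low2}
p(\beta)\ge\tfrac32\log\sigma-C.
\end{equation}
It turns out that the power $\frac32$ cannot be achieved without aligning a sublattice.

\begin{lemma}\label{lem:soft}
Fix $\ell\ge1$. Uniformly over translation-invariant Gibbs states of \eqref{H2}, the event
\[
|S_x\times S_y|\le C\ell\,\sigma^{1/3}\quad\text{for all }x,y\in Q_\ell
\]
has probability at least $\frac12-o(1)$ as $\beta\to\infty$.
\end{lemma}

\begin{proof}
Put $\psi(y,y')=\sigma+|S_y\times S_{y'}|$. For perpendicular unit lattice vectors $v,v'$, define $\tau_x(v,v')$ by
\[
\psi(x-v,x-v')=\sigma^{\tau_x(v,v')}.
\]
Fix an orthonormal basis $v_1,\dots,v_d$ of lattice vectors, and order $\Z^d$ lexicographically in the corresponding coordinates. Let $\zeta_x$ be the minimum of the four numbers
\begin{equation}\label{four}
\tau_x(v_1,v_j),\qquad 1-\tau_{x+v_j}(v_1,v_j),\qquad j=2,3.
\end{equation}
These depend only on $S_x$ and on spins at earlier sites, and
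\[
\sigma^{\zeta_x}\le\sum_{j=2,3}\Bigl\{\psi(x-v_1,x-v_j)+\frac{\sigma}{\psi(x,x+v_j-v_1)}\Bigr\}.
\]

For any unit vectors $A,B$ and $\sigma\le\frac12$ we have
\[
\int e^{-\beta(S\cdot A)^2-\beta(S\cdot B)^2}\dd S\le\frac{C\sigma^2}{\sigma+|A\times B|},
\qquad
\int\frac{e^{-\beta(S\cdot A)^2}}{\sigma+|S\times B|}\,\dd S\le C\sigma\log\frac1\sigma.
\]
The first bound holds because $(S\cdot A)^2+(S\cdot B)^2\ge S_1^2+\frac12|A\times B|^2S_2^2$ in suitable orthonormal coordinates. For the second, the integral of $e^{-\beta(S\cdot A)^2}$ over any cap of radius $r$ is at most $C\sigma r$. Sum this over caps centered at $\pm B$ with dyadic radii $r\ge\sigma$. Therefore, whatever the earlier spins are,
\[
\int\sigma^{\zeta_x}\exp\Bigl\{-\beta\sum_{i=1}^d(S_x\cdot S_{x-v_i})^2\Bigr\}\dd S_x\le C\sigma^2\log\frac1\sigma .
\]

Integrate the spins of a large cube $\Lambda$ in decreasing order. The DLR equations and \eqref{low2} give, at fixed $\beta$,
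\[
\Bigl\langle\prod_{x\in\Lambda}\sigma^{\zeta_x}\Bigr\rangle
\le\Bigl(C\sigma^{1/2}\log\frac1\sigma\Bigr)^{|\Lambda|}e^{o(|\Lambda|)}.
\]
By Jensen's inequality, $\langle\zeta_x\rangle\ge\frac12-o(1)$ as $\beta\to\infty$. On the other hand, translation invariance shows that the \emph{average} of the four numbers \eqref{four} has expectation exactly $\frac12$. So each of them differs from $\zeta_x$ by $o(1)$ in $L^1$.

This holds for every choice of basis, and $\tau_x(v,v')$ is symmetric in $v,v'$. It follows that, up to $o(1)$ in $L^1$, the number $\tau_x(v,v')$ equals $\tau_x:=\tau_x(e_1,e_2)$ for all $v,v'$, and $\tau_x+\tau_y=1$ for neighbors $x,y$. Since $\tau_0$ and $\tau_{e_1}$ have the same law, $\tau_{e_1}\ge\frac25$ with probability at least $\frac12-o(1)$. On this event, apart from a set of probability $o(1)$, we have $\tau_x(v,v')\ge\frac13$ for all $v,v'$ and all odd $x\in[-\ell,\ell]^d$. Then the spins at any two sites of $Q_\ell$ that differ by a root are collinear to within $\sigma^{1/3}$. Any two sites of $Q_\ell$ are joined by at most $C\ell$ such steps.
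\end{proof}

\section{Proof of long-range order}\label{sec:LRO}

We return to the general Hamiltonian \eqref{H}, with $\beta$ and $\phi$ fixed. For a root $\alpha$, the \emph{height} $\alpha\cdot x$ maps $\LL$ onto $\Z$ and changes by at most one along a bond. The reflection
\[
\theta_\alpha x=x-(\alpha\cdot x)\alpha
\]
preserves $\LL$, each coset of $Q$, and both types of bonds.

\subsection{Reflection positivity}
Our goal here is the third observation from the outline.

\begin{proposition}\label{prop:RP}
There is a Gibbs state, invariant under translations and under all $\theta_\alpha$, whose two-point function $G(x)=\langle\phi_0\cdot\phi_x\rangle$ satisfies
\begin{equation}\label{RP}
\sum_{x,y}f(x)f(y)\,G(x-\theta_\alpha y)\ge0
\end{equation}
for every root $\alpha$ and every finitely supported real $f$ on $\{x\in\LL:\alpha\cdot x\ge0\}$.
\end{proposition}

We first construct the perturbation. Given $\alpha$, write $\theta=\theta_\alpha$, and let $\LL_0$ and $\LL_+$ be the sets of sites of zero and positive height. Each layer of constant height is a translate of the lattice $\LL_0$. For real $f\in\ell^1(\LL_0\cup\LL_+)$, define the positive semidefinite kernel
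\[
R_f(x,y)=\sum_{a\in\LL_0}f(x-a)f(y-a),\qquad x,y\in\LL_0\cup\LL_+.
\]
Note that $\sum_y|R_f(x,y)|\le\|f\|_1^2$.

\begin{lemma}\label{lem:J}
There is a rotation-invariant function $J$ on $\R^d\setminus\{0\}$, with $|J(x)|\le Ce^{-|x|}$ for $|x|\ge\frac12$, that has the following property. For each root $\alpha$ and each $f$ in a dense subset of $\ell^1(\LL_0\cup\LL_+)$, there is $c_f>0$ such that the kernel
\[
J(x-\theta y)-c_fR_f(x,y)
\]
is positive semidefinite on $\LL_+$.
\end{lemma}

\begin{proof}
Let $Y_\mu$ be the Green function of $-\Delta+\mu^2$ on $\R^d$, and put
\[
J=2(2\pi)^{d-1}\int_1^\infty Y_\mu\,\mu\,\dd\mu .
\]
Let $x'$ be the projection of $x$ onto $\alpha^\perp$ and let $r=\alpha\cdot x/\sqrt2$. For $r\ne0$,
\[
Y_\mu(x)=\frac1{(2\pi)^{d-1}}\int_{\alpha^\perp}\frac{e^{\ii p\cdot x'-\omega|r|}}{2\omega}\,\dd p,
\qquad\omega=\sqrt{|p|^2+\mu^2}.
\]
Changing variables from $\mu$ to $\omega$ gives
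\[
J(x)=\int_\Omega e^{\ii p\cdot x'-\omega|r|}\,\dd p\,\dd\omega,
\qquad
\Omega=\bigl\{(p,\omega):\omega>\sqrt{1+|p|^2}\bigr\}.
\]
Taking $x'=0$ and using rotation invariance proves the decay.

For $x\in\LL_+$, let $\chi_x=e^{\ii p\cdot x'-\omega r}$. These functions belong to the real Hilbert space of those $g\in L^2(\Omega)$ with $g(-p,\omega)=\overline{g(p,\omega)}$, and
\[
J(x-\theta y)=(\chi_x,\chi_y).
\]
Take $g\in C_c^\infty(\Omega)$ in this space. Let $f(x)=(g,\chi_x)$ on $\LL_+$, and let $f$ be any finitely supported function on $\LL_0$. Integration by parts in $p$ gives $|f(x)|\le C_g(1+|x'|)^{-d}e^{-r}$ on $\LL_+$, so $f$ is summable.

For $a\in\LL_0$ and $x\in\LL_+$ we have $f(x-a)=(g_a,\chi_x)$, where $g_a=e^{\ii p\cdot a}g$. The Gram matrix $(g_a,g_{a'})$ decays rapidly in $a-a'$, so it is a bounded operator on $\ell^2(\LL_0)$. Hence there is $c_f>0$ such that
\[
c_f\sum_{a\in\LL_0}(g_a,\chi)^2\le(\chi,\chi)\qquad\text{for all }\chi.
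\]
For finite linear combinations $\chi$ of the $\chi_x$, this is the asserted positivity.

It remains to show that the functions $(g,\chi_x)$ are dense in $\ell^1(\LL_+)$. Suppose that a bounded real sequence $(z_x)$ annihilates them all. By complex linearity, the same then holds for every $g\in C_c^\infty(\Omega)$. Take $g=\overline{g_1(p)g_2(\omega)}$, with $g_1\in C_c^\infty(\alpha^\perp)$ and $g_2$ supported at large $\omega$. Varying $g_2$, we find
\[
\sum_{j\ge1}e^{-\omega j/\sqrt2}\sum_{\alpha\cdot x=j}z_x\,\widehat g_1(x')=0
\qquad\text{for all large }\omega,
\]
where $\widehat g_1(x')=\int g_1(p)e^{\ii p\cdot x'}\dd p$. This is a power series with bounded coefficients, so each inner sum vanishes. The functions $\widehat g_1$ are dense in the Schwartz space, and thus $z=0$. Density follows from the Hahn--Banach theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:RP}]
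Let $V=\sum_{\{x,y\}}J(x-y)\,\phi_x\cdot\phi_y$, where the sum runs over unordered pairs of distinct sites. Fix $t>0$, and let $G_t$ be the two-point function of \emph{any} translation-invariant Gibbs state for the exponent $-\beta\HH+tV$. We claim that $G_t$ satisfies \eqref{RP}. Since $G_t$ is bounded, it suffices to treat a fixed $\alpha$ and an $f$ from Lemma~\ref{lem:J}. We rescale $f$ so that $c_f=1$.

Let $b$ be a large even integer, and call the planes of height $jb$, $j\in\Z$, \emph{walls}. Obtain $V_b$ from $V$ by deleting every pair that is strictly separated by two or more walls. The deleted pairs are at distance at least $b/\sqrt2$, so their total strength per site is at most $Ce^{-b/2}$. Put
\[
W_0=\sum_{0\le\alpha\cdot x,\ \alpha\cdot y\le b}R_f(x,y)\,\phi_x\cdot\phi_{\theta y},
\]
where both heights range over $\{0,\dots,b\}$. Let $W_j$ be the translate of $W_0$ by $jb\alpha/2$, and let $W=\sum_jW_j$. Both $V_b$ and $W$ are periodic, absolutely summable, and invariant under reflection in each wall. Moreover, $W_j$ has no term that strictly straddles a wall other than the $j$-th.

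For $s\in[0,1]$, consider the exponent
\begin{equation}\label{interp}
-\beta\HH+tV_b-stW
\end{equation}
on the finite cylinder obtained by keeping the sites with $|x'|\le L$ and identifying $x$ with $x+Lb\alpha$. Here $L\ge4$ is an integer. Each wall, together with the opposite wall, cuts the cylinder into two mirror halves. The terms of \eqref{interp} that strictly straddle the wall of height zero add up to
\[
t\sum_{x,y}\bigl(J(x-\theta y)-sR_f(x,y)\bigr)\,\phi_x\cdot\phi_{\theta y},
\]
where $x$ and $y$ range over the sites of the cylinder with heights in $\{1,\dots,b\}$. By Lemma~\ref{lem:J}, this is a sum of products of a real function with its mirror image. The same holds at every other wall. Each remaining term is supported in one of the two closed halves, and their sum is symmetric.

Condition on the spins in the two walls and expand the exponential of the straddling terms. This shows, as usual, that the Gibbs measure of \eqref{interp} is reflection positive in each wall. Since $R_f$ is positive semidefinite, each $W_j$ has nonnegative expectation. So the partition function is nonincreasing in $s$.

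Write $\mathcal P(\Psi)$ for the pressure per site of the exponent $-\beta\HH+t\Psi$. Letting $L\to\infty$ and using (F1), we get
\[
\mathcal P(V_b-W)\le\mathcal P(V_b)\le\mathcal P(V)+Cte^{-b/2}.
\]
The cylinder has now disappeared. Applying (F2) in our translation-invariant state gives
\[
\mathcal P(V_b-W)\ge\mathcal P(V)-Cte^{-b/2}-\frac tb\sum_{x,y}f(x)f(y)\,G_t(x-\theta y),
\]
where the sum is over $x,y\in\LL$ with heights in $\{0,\dots,b\}$. The last term is $t$ times the mean density of $W$, because one layer in $b$ is a wall. Hence the sum is at least $-Cbe^{-b/2}$, and letting $b\to\infty$ proves the claim.

The reflections $\theta_\alpha$ generate a finite group of symmetries of $-\beta\HH+tV$. By averaging, we may choose the state to be invariant under this group. Now let $t\downarrow0$ along a subsequence and use (F3). The invariances and \eqref{RP} pass to the limit.
\end{proof}

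\subsection{Oblique mirrors}\label{sec:IR}
Fix the state from Proposition~\ref{prop:RP}. By Bochner's theorem there is a finite positive measure $\nu$ on $\widehat Q$ with
\[
G(x)=\int e^{\ii k\cdot x}\,\nu(\dd k),\qquad x\in Q.
\]
Let $w_\alpha(k)=\sin^2(k\cdot\alpha/2)$. Let $X_\alpha$ denote the averaging of a measure or function on $\widehat Q$ over the translations by $s\alpha$ with $s\in[0,2\pi]$. These translations form a circle subgroup, since $\alpha\in Q^*$.

\begin{lemma}\label{lem:Harnack}
For every root $\alpha$ we have the inequalities of measures
\begin{equation}\label{Har1}
w_\alpha\nu\le2X_\alpha(w_\alpha\nu)\le4\nu .
\end{equation}
If $\alpha'$ is a root with $\alpha\cdot\alpha'=\pm1$, then
\begin{equation}\label{Har2}
w_\alpha\nu\le8X_\alpha(w_{\alpha'}\nu).
\end{equation}
\end{lemma}

\begin{proof}
We first pass to a product lattice. The lattice $Q'=Q\cup(Q+\alpha/2)$ is the orthogonal sum of $\Z\alpha/2$ and the projection $\Pi$ of $Q$ onto $\alpha^\perp$. Extend $G|_Q$ by zero to a function $G'$ on $Q'$. Its spectral measure $\nu'$ is the symmetric lift of $\nu$ to the double cover $\widehat\Pi\times(\R/2\pi\Z)$ of $\widehat Q$. The second coordinate is $\vartheta=k\cdot\alpha/2$. On the cover $w_\alpha=\sin^2\vartheta$, and $X_\alpha$ is averaging over $\vartheta$. It suffices to prove \eqref{Har1} for $\nu'$.

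The kernel $G'(x-\theta y)$ is real and symmetric, because $G'$ is even and $\theta$-invariant. It is also positive semidefinite on the points of $Q'$ with nonnegative height. Indeed, it does not couple the two cosets of $Q$. On $Q$, positivity is \eqref{RP}. On $Q+\alpha/2$, a shift by $-\alpha/2$ turns it into positivity for the mirror of height $-1$, which follows from \eqref{RP} by a translation of $\LL$.

Let $u$ be a trigonometric polynomial on $\widehat\Pi$, and let $\nu_u$ be the $\vartheta$-marginal of $|u|^2\nu'$. Its Fourier coefficients $g(j)$ are bounded and even in $j$. Testing the kernel on product functions shows that the matrix $(g(i+j))_{i,j\ge0}$ is positive semidefinite. By Hamburger's moment theorem and boundedness, there is a positive measure $\rho$ on $[-1,1]$ with $g(j)=\int\lambda^{|j|}\rho(\dd\lambda)$. Thus, apart from possible atoms at $0$ and $\pi$, the measure $\nu_u$ has density
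\[
\int_{(-1,1)}\frac{1-\lambda^2}{1-2\lambda\cos\vartheta+\lambda^2}\,\rho(\dd\lambda)
\]
with respect to $\dd\vartheta/2\pi$. The denominator equals $(\lambda-\cos\vartheta)^2+\sin^2\vartheta$, so it lies between $\sin^2\vartheta$ and $4$. With
\[
D=\int(1-\lambda^2)\,\rho(\dd\lambda)=g(0)-g(2)=2\int\sin^2\vartheta\,\dd\nu_u,
\]
we obtain
\[
\sin^2\vartheta\;\nu_u\le D\,\frac{\dd\vartheta}{2\pi}\le4\nu_u .
\]
This is \eqref{Har1} tested against $|u|^2$ times a nonnegative continuous function of $\vartheta$. Sums of such products are uniformly dense among nonnegative continuous functions, so \eqref{Har1} follows.

If $\alpha\cdot\alpha'=\pm1$, then $X_\alpha w_{\alpha'}=\frac12$ identically. Multiply the second inequality in \eqref{Har1} by $w_{\alpha'}$ and apply $X_\alpha$. The result is $X_\alpha(w_\alpha\nu)\le4X_\alpha(w_{\alpha'}\nu)$, which together with the first inequality gives \eqref{Har2}.
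\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:IR}]
For $d\ge3$, the group generated by the $\theta_\alpha$ acts transitively on the roots. So $\delta$ does not depend on $\alpha$, and $\int w_\alpha\,\dd\nu=\delta/4$. Consider the roots
\[
\alpha_j=e_1+e_{j+1}\quad(1\le j\le d-1),\qquad\alpha_d=e_1-e_2 .
\]
They are linearly independent, and consecutive ones have inner product $1$. Apply \eqref{Har2} $d-1$ times and then \eqref{Har1}:
\[
w_{\alpha_1}\nu\le2\cdot8^{d-1}X_{\alpha_1}\cdots X_{\alpha_d}(w_{\alpha_d}\nu).
\]
The measure on the right is invariant under all translations of $\widehat Q$, so it equals $\frac12\,8^{d-1}\delta\,\dd k$. By symmetry, the same bound holds for every root. Since $2w_\alpha=1-\cos k\cdot\alpha$, we conclude that $E\,\nu\le8^{d-1}\delta\,\dd k$. This is \eqref{IR} with $m^2=\nu(\{0\})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
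Take $\phi(S)=S$ and $c_d=1/(16\kappa_0)$. A root is a sum of two axial steps, so $\delta\le8c_d$. Then \eqref{block} with $\ell=0$ gives $1-m^2\le\frac12$. Hence some $Q$-ergodic component has $|M|^2\ge\frac12$, and it is a Gibbs state by (F3).

For the last assertion, normalize $u(1)=0$. Confining all spins to a small cap shows that $p(\beta)/\beta\to0$. By (F2), the energy density of any translation-invariant Gibbs state is at most $-p(\beta)/\beta$. So $\langle S_x\cdot S_y\rangle\to1$ on bonds, uniformly over these states.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Neel}]
Apply Theorem~\ref{thm:IR} with $\phi(S)=S$. Lemma~\ref{lem:energy} gives $\delta\le C/\beta$. By \eqref{block} with $\ell=0$ and by translation invariance, the sum of the variances of $S_0$ and $S_h$, averaged over the $Q$-ergodic components, is at most $C/\beta$. Choose a component in which this sum is at most $C/\beta$. It is a $Q$-invariant Gibbs state.

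Let $\ba$ and $\ba'$ be the directions of $\langle S_0\rangle$ and $\langle S_h\rangle$ in this state. Then
\[
\bigl\langle|S_0-\ba|^2\bigr\rangle=2\bigl(1-|\langle S_0\rangle|\bigr)\le C/\beta,
\]
and likewise at $h$. Periodicity and Lemma~\ref{lem:energy} extend this to \eqref{near}.

Let $z$ be any limit point of $\ba\cdot\ba'$ as $\beta\to\infty$. The two parts of Theorem~\ref{thm:SW} give $F(z)\le F(1)$, so $|z|=1$ by \eqref{min}. Therefore $\min_\pm|\ba'\mp\ba|\to0$.

The reflection $x_1\mapsto-x_1$ is a symmetry of \eqref{H1}. It preserves $\eta$ on $\Z^d$ and reverses it on $\Z^d+h$, so both signs occur. A global rotation moves $\ba$ to any prescribed direction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RP2}]
Apply Theorem~\ref{thm:IR} with $\phi(S)=S\otimes S$ and the Hilbert--Schmidt norm, so that $|\phi|=1$ and $\delta\le2$. Fix a small $\epsilon'>0$. By \eqref{block}, we can choose $\ell$, independently of $\beta$, such that $|\bar\phi_\ell-M|\le\epsilon'$ with probability at least $\frac34$. By Lemma~\ref{lem:soft}, for large $\beta$ we have $|\bar\phi_\ell|\ge1-\epsilon'$ with probability at least $\frac13$. Hence some $Q$-ergodic component has $|M|\ge1-2\epsilon'$.

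In that component, $M=\langle S_x\otimes S_x\rangle$ for all even $x$. This matrix is nonnegative with trace one, so its largest eigenvalue is at least $|M|^2\ge1-4\epsilon'$. Let $\ba$ be a corresponding unit eigenvector. Then $\langle(S_x\cdot\ba)^2\rangle\ge1-4\epsilon'$ for even $x$.

The component is a periodic Gibbs state. By (F2) and \eqref{low2}, its energy density is at most $C\beta^{-1}\log\beta$. For an odd site $y$ with a neighbor $x$,
\[
\bigl\langle(S_y\cdot\ba)^2\bigr\rangle\le2\bigl\langle(S_y\cdot S_x)^2\bigr\rangle+2\bigl\langle|S_x\times\ba|^2\bigr\rangle\le C\beta^{-1}\log\beta+8\epsilon'.
\]
Take $\epsilon'=\epsilon/16$, let $\beta$ be large, and rotate $\ba$ to the prescribed direction.
\end{proof}

\end{document}
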